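\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\title[Interior singularities of the pluricomplex Green function]{Branched Curves and Interior Singularities of the Pluricomplex Green Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In every dimension $n\ge2$, we construct smoothly bounded strongly pseudoconvex domains whose pluricomplex Green function with one pole fails to be twice differentiable along an interior real hypersurface. This settles the interior regularity problem recorded by Dinew, Guedj and Zeriahi, and shows that the known $C^{1,1}$ regularity is optimal inside the domain. The examples can be star-shaped and arbitrarily $C^{1,\alpha}$-close to the ball. We also exhibit an explicit domain with real analytic boundary in which regularity fails for every pole when $n\ge3$, and for an open set of poles when $n=2$. Comparison along holomorphic discs identifies the Green function with a smooth model on a cone. Just outside the cone, pairs of discs merge into branched curves, which push the Green function below the model by a quadratic amount.
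\end{abstract}
\maketitle

\section{Introduction and main results}

The Green function of a strongly pseudoconvex domain can lose smoothness at the boundary, or between the pole and the boundary. The first phenomenon has been known since 1988. We show that the second occurs, along holomorphic discs that run all the way into the pole. We first obtain it for small perturbations of the ball, and then for one explicit real analytic domain with varying pole.

A plurisubharmonic function $u$ has a \emph{pole} at $a$ if $u\le\log|\cdot-a|+O(1)$ near $a$. For a bounded domain $\Omega\subset\C^n$, the Green function $G_\Omega(\cdot,a)$ is the largest negative plurisubharmonic function on $\Omega$ with a pole at $a$. Suppose that $\partial\Omega$ is smooth. Lempert \cite{lempert} proved that $G_\Omega(\cdot,a)$ is smooth on $\overline\Omega\setminus\{a\}$ when $\Omega$ is strongly convex. When $\Omega$ is strongly pseudoconvex, it is $C^{1,1}$ there, by work of Guan \cite{guan} and B\l ocki \cite{blocki}.

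Bedford and Demailly \cite{bedford-demailly} showed that in the second case it need not be $C^2$ up to the boundary. With two poles, interior $C^2$ regularity fails already in the ball \cite{coman,edigarian-zwonek}. Dinew, Guedj and Zeriahi \cite[Section~3]{dgz} note that no such example is known with one pole, and record the following problem as open: for a smoothly bounded strongly pseudoconvex domain, is
\begin{equation}\label{eq:question}
 G_\Omega(\cdot,a)\in C^2(\Omega\setminus\{a\})\,?
\end{equation}

Call a point of $\Omega\setminus\{a\}$ \emph{singular} if $G_\Omega(\cdot,a)$ has no second-order Taylor expansion there and its Laplacian is not continuous on any neighborhood of the point. A single singular point disproves \eqref{eq:question}.

\begin{theorem}\label{thm:main}
Let $n\ge2$. For all small $\eps>0$ there is a bounded, star-shaped, strongly pseudoconvex domain $\Omega^\eps\subset\C^n$ with $C^\infty$ boundary such that:
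\begin{enumerate}
\item the singular set of $G_{\Omega^\eps}(\cdot,0)$ contains a real analytic hypersurface whose closure contains $0$ and meets $\partial\Omega^\eps$;
\item as $\eps\to0$, suitable defining functions of $\Omega^\eps$ stay bounded in $C^2$ and converge to that of the unit ball in $C^{1,\alpha}$ for every $\alpha<1$.
\end{enumerate}
\end{theorem}

The convergence cannot be improved to $C^2$, since the domains would then be strongly convex and Lempert's theorem would apply.

The failure also occurs for real analytic boundaries, and it does not depend on a special choice of pole. Set
\begin{equation}\label{eq:omega-n}
 \Omega_n=\bigl\{(z,w)\in\C^*\times\C^{n-1}:
   \bigl|\log|z|\bigr|<\pi/2,\ |w|^2<\cos\log|z|\bigr\}.
\end{equation}
This is a bounded strongly pseudoconvex domain with real analytic boundary.

\begin{theorem}\label{thm:analytic}
The singular set of $G_{\Omega_n}(\cdot,a)$ contains a holomorphic disc through $a$, with $a$ removed, in each of the following cases:
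\begin{enumerate}
\item[(a)] $n\ge2$ and $a=(z_0,0)$;
\item[(b)] $n\ge3$ and $a$ is any point of $\Omega_n$;
\item[(c)] $n=2$ and $a$ lies in a certain open set, which contains
\[
 \{(z,w):|z|=1,\ 2/(1+\cosh\pi)<|w|^2<1\}.
\]
\end{enumerate}
In cases {\rm(a)} and {\rm(c)} the singular set contains a real hypersurface.
\end{theorem}

In all these examples, $G_\Omega(\cdot,a)$ is not $C^2$ on any punctured neighborhood of the pole. The singularity is also visible in the Azukawa metric at $a$ (Corollary~\ref{cor:azukawa}).

\subsection*{Construction and relation to earlier work}
We follow the scheme that Guo and Sheng \cite{guo-sheng} use for weak K\"ahler geodesics. One begins with an explicit model and changes the data by a correction of one sign, supported away from the boundaries of a family of null curves. The sign gives one inequality between the model and the true solution. Comparison along the curves, which may be branched, gives the other. They study the inside of the preserved region, where the solution is smooth. We follow the preserved region to its edge and prove that the edge is singular.

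Several ingredients come from elsewhere. The domain \eqref{eq:omega-n} is a spherical domain of Burns and Shnider \cite{burns-shnider}. For the ball, the curves in Lemma~\ref{lem:curves} are extremal discs for the two-pole Green function computed by Coman \cite{coman} and by Edigarian and Zwonek \cite{edigarian-zwonek}. The competitors in Theorem~\ref{thm:preservation} are built from Hele--Shaw envelopes, as in the duality of Ross and Witt Nystr\"om \cite{ross-discs}.

Ross and Witt Nystr\"om also discovered that self-tangency of a Hele--Shaw domain obstructs regularity. For a Dirichlet problem on $\mathbb P^1\times\overline\D$, it produces boundary points where the solution is not twice differentiable \cite[Theorem~B]{ross-duality}. Tangency along an arc produces an open set of total degeneration \cite{ross-maximal}. Here tangency at isolated points is shown to create interior singularities, and this permits real analytic examples. Our proofs use only classical potential theory.

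Sections~\ref{sec:model}--\ref{sec:preservation} prove Theorem~\ref{thm:main} and cases (a) and (b) of Theorem~\ref{thm:analytic}. Case (c) occupies Section~\ref{sec:poles}, and the Azukawa metric is treated in Section~\ref{sec:consequences}.

\section{The model and its branched null curves}\label{sec:model}

Fix integers $k,l\ge1$ and a number $\lambda>0$. The model domain is
\[
 E=\{(\xi,\eta)\in\B^k\times\C^l:|\eta|^2<(1-|\xi|^2)^\lambda\}.
\]
Its Minkowski functional $M$ satisfies $(|\xi|/M)^2+(|\eta|/M)^{2/\lambda}=1$. Where $\eta\ne0$, the function $M$ is real analytic and $\partial M/\partial|\eta|>0$. For unit vectors $\mathbf e\in\C^k$, $\mathbf e'\in\C^l$ and $0\le q\le1$, consider the disc
\[
 \ell_q(\zeta)=\zeta\bigl(q\mathbf e,(1-q^2)^{\lambda/2}\mathbf e'\bigr),
 \qquad\zeta\in\D.
\]
Then $M(\ell_q(\zeta))=|\zeta|$. Let $u$ be a negative plurisubharmonic function on $E$ with a pole at the origin, and put
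\begin{equation}\label{eq:defect}
 v(\zeta,q)=\log|\zeta|-u(\ell_q(\zeta)).
\end{equation}
This function extends across $\zeta=0$ and is superharmonic in $\zeta$, or identically $+\infty$. It is nonnegative by the minimum principle. Hence
\begin{equation}\label{eq:schwarz}
 u\le\log M\qquad\text{on }E.
\end{equation}

A second pole improves this bound. For $0<p<1$, write $P=p^2$ and $b=2p/(1+P)$. Thus $p$ is the hyperbolic midpoint of $0$ and $b$.

\begin{lemma}[Comparison on a branched curve]\label{lem:curves}
Let $k=l=1$, and let $u$ be negative and plurisubharmonic on $E$, with poles at $(0,0)$ and $(b,0)$. Put
\[
 Z(m,q)=m\left(q,\Bigl[1-q^2+\frac{(1+m)(q-p)^2}{1-Pm}\Bigr]^{\lambda/2}\right).
\]
There is $\delta>0$ such that $Z(m,q)\in E$ and $u(Z(m,q))\le\log m$ whenever $1/4\le m\le3/4$ and $p<q<p+\delta$.
\end{lemma}

\begin{proof}
For $2<J<P+1/P$, set
\[
 C_J=\{(m,x)\in\overline\D\times\C:(1-Pm)^2x^2=P(1-Jm+m^2)\},
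 \qquad g(m)=\frac{\sqrt{1+P^2-JP}}{1-Pm}.
\]
The polynomial $1-Jm+m^2$ has one simple root in $\D$ and none on the circle. So $C_J$ is a compact bordered Riemann surface, and it is a branched double cover of the $m$-disc. For $|m|=1$ we have $|1-Jm+m^2|=J-2\Re m$, whence
\[
 |x|^2+|g|^2=\frac{P(J-2\Re m)+1+P^2-JP}{|1-Pm|^2}=1.
\]
The maximum principle gives $|x|^2+|g|^2\le1$ on $C_J$. In particular $|x|<1$. Define
\[
 \xi=\frac{p-x}{1-px},\qquad \Theta=\frac{\sqrt{1-P}\,g}{1-px}.
\]
Since $1-|\xi|^2=(1-P)(1-|x|^2)/|1-px|^2$, we have $|\Theta|^2\le1-|\xi|^2$. The factors $1-Pm$ and $1-px$ have positive real part, so their principal powers define a holomorphic function $\Theta^\lambda$ on $C_J$. Therefore $f_J=(\xi,m\Theta^\lambda)$ maps the interior of $C_J$ into $E$.

Over $m=0$ lie the two points $x=\pm p$. At each of them $m$ is a local coordinate, and $f_J$ sends them to the two poles of $u$. Hence $u\circ f_J-\log|m|$ extends subharmonically across these points. Its upper limit on the boundary is at most zero, so
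\begin{equation}\label{eq:curve-bound}
 u\circ f_J\le\log|m|.
\end{equation}

Now take $m\in[1/4,3/4]$ and $q>p$, and put $x=(p-qm)/(1-pqm)$, so that $\xi=qm$. There is a unique real $J$ for which $(m,x)$ satisfies the equation of $C_J$. At $q=p$ we have $x=p(1-m)/(1-Pm)>0$ and $J=2$. Since $x$ is strictly decreasing in $q$, we get $2<J<P+1/P$ for $p<q<p+\delta$, with $\delta$ independent of $m$. Eliminating $J$ between $x^2$ and $g^2$ gives
\[
 mg^2=x^2+\frac{m-P}{1-Pm}.
\]
Using $1-px=(1-P)/(1-pqm)$, we obtain
\begin{align*}
 \Theta^2
 &=\frac{(p-qm)^2(1-Pm)+(1-pqm)^2(m-P)}{m(1-P)(1-Pm)}\\
 &=\frac{(1+P)(1+q^2m)-2pq(1+m)}{1-Pm}
  =1-q^2+\frac{(1+m)(q-p)^2}{1-Pm}.
\end{align*}
As $\Theta>0$, this says that $f_J(m,x)=Z(m,q)$. The lemma follows from \eqref{eq:curve-bound}.
\end{proof}

\begin{proposition}\label{prop:drop}
Let $k,l\ge1$, and let $u$ be negative and plurisubharmonic on $E$, with poles at $(0,0)$ and $(b\mathbf e,0)$. Form $\ell_q$ with this $\mathbf e$ and any $\mathbf e'$. Then
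\begin{equation}\label{eq:drop}
 \liminf_{q\downarrow p}\frac{v(\zeta,q)}{(q-p)^2}>0
 \qquad(\zeta\in\D).
\end{equation}
Suppose in addition that, for some $p'<p$,
\begin{equation}\label{eq:shell}
 u=\log M\qquad\text{on }E\cap\{p'M\le|\xi|\le pM\}.
\end{equation}
Then at each point $\ell_p(\zeta)$ with $0<|\zeta|<1$, the function $u$ has no second-order Taylor expansion. Moreover, in any holomorphic coordinates, its Laplacian is not continuous near that point.
\end{proposition}

\begin{proof}
For \eqref{eq:drop} we restrict to $\C\mathbf e\times\C\mathbf e'$ and may assume $k=l=1$. Write $M(Z(m,q))=mN(m,q)$. We have $M(q,(1-q^2)^{\lambda/2})=1$ and $\partial M/\partial|\eta|>0$. So $N$ is smooth near $[1/4,3/4]\times\{p\}$, and
\[
 N(m,q)=1+\kappa(m)(q-p)^2+O(|q-p|^3),\qquad\kappa>0.
\]
By homogeneity, $Z(m,q)=\ell_{q'}(m')$ with $(m',q')=(mN,q/N)$. Lemma~\ref{lem:curves} gives
\[
 v(m',q')\ge\log N(m,q)\qquad(p<q<p+\delta).
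\]
The map $(m,q)\mapsto(m',q')$ agrees with the identity to first order along $q=p$. It is therefore a diffeomorphism near that segment, and it preserves the side $q>p$. Consequently there is $c>0$ such that
\[
 v(m',q')\ge c(q'-p)^2\qquad(1/3\le m'\le2/3)
\]
for all $q'>p$ close to $p$. Let $\omega$ be the harmonic measure of $[1/3,2/3]$ in $\D$, extended by $1$ on this segment. Since $v(\cdot,q')$ is nonnegative and superharmonic, it is at least $c(q'-p)^2\omega$ on $\D$. As $\omega>0$, this proves \eqref{eq:drop}.

Now assume \eqref{eq:shell} and fix $0<|\zeta|<1$. The function $\log M$ is smooth near $\ell_p(\zeta)$, so it suffices to study $V=\log M-u$. Along the smooth curve $q\mapsto\ell_q(\zeta)$, the function $V$ vanishes for $p'\le q\le p$. For $q>p$ close to $p$, it is bounded below by a positive multiple of $(q-p)^2$. This excludes a second-order expansion.

Suppose that $\Delta V$ were continuous near $\ell_p(\zeta)$. It would vanish at that point, because $V=0$ on an open set having the point in its closure. Also $V\ge0$ by \eqref{eq:schwarz}, and $V(\ell_p(\zeta))=0$. Harnack's inequality for Poisson's equation on concentric balls then gives
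\[
 \sup_{B(r)}V\le Cr^2\sup_{B(2r)}|\Delta V|=o(r^2).
\]
This contradicts \eqref{eq:drop}.
\end{proof}

\section{Repairing the weight}\label{sec:weights}

We look for maps from $E$ that send its two poles to a single point. Let $\Sigma\subset\C^k$ be a bounded domain, and let $\varphi$ be a continuous plurisubharmonic function on $\Sigma$ that is bounded below. The associated Hartogs domain is
\[
 \Omega(\varphi)=\{(z,w)\in\Sigma\times\C^l:|w|^2<e^{-\varphi(z)}\}.
\]
Write $B_p=\{\xi\in\C^k:|\xi|<p\}$. We say that $\varphi$ has a \emph{touching model} at $z_0\in\Sigma$ if there are $\lambda>0$, $p\in(0,1)$ and holomorphic maps $F:\B^k\to\Sigma$, $h:\B^k\to\C$ such that $F(0)=z_0$ and:
\begin{enumerate}
\item[(T1)] the correction $\beta=-\lambda\log(1-|\xi|^2)+2\Re h-\varphi\circ F$ is nonnegative on $\B^k$ and vanishes on $B_p$;
\item[(T2)] $F$ is injective on $B_p$;
\item[(T3)] $F(b\mathbf e)=z_0$ for some unit vector $\mathbf e$, where $b=2p/(1+p^2)$.
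\end{enumerate}

The first examples need no correction. Use \eqref{eq:omega-n} also for $n=1$, where it defines an annulus, and put
\[
 \varphi_k(z,w)=-\log\bigl(\cos\log|z|-|w|^2\bigr)\qquad\text{on }\Omega_k.
\]
Then $\Omega(\varphi_k)=\Omega_{k+l}$. We normalize the invariant distance of the ball by $d(0,\xi)=\operatorname{artanh}|\xi|$.

\begin{lemma}\label{lem:spherical}
For $n\ge2$, the domain $\Omega_n$ is strongly pseudoconvex with real analytic boundary. For $k\ge1$, the weight $\varphi_k$ is plurisubharmonic and has a touching model at every point of $\Omega_k$, with $\lambda=1$ and $\beta=0$.
\end{lemma}

\begin{proof}
The defining function $\rho=|w|^2-\cos\log|z|$ satisfies $\rho_{z\bar z}=\cos(\log|z|)/(4|z|^2)$. At boundary points with $w\ne0$, it is therefore strictly plurisubharmonic and $d\rho\neq0$. At boundary points with $w=0$, we have $\rho_z\ne0$. The complex tangent space there is $\{dz=0\}$, on which the Levi form is positive.

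Let $S_k=\{(\sigma,\tau)\in\C\times\C^{k-1}:\Re\sigma>|\tau|^2\}$. The map
\begin{equation}\label{eq:covering}
 S_k\longrightarrow\Omega_k,\qquad
 (\sigma,\tau)\longmapsto(\sigma^{i},\sigma^{-1/2}\tau)
\end{equation}
is a covering, with deck group generated by $\gamma(\sigma,\tau)=(e^{2\pi}\sigma,e^\pi\tau)$. It pulls $\varphi_k$ back to $-\log(\Re\sigma-|\tau|^2)+\log|\sigma|$. Under the Cayley transform $(\sigma,\tau)=(1+\xi_1,\xi')/(1-\xi_1)$,
\[
 \Re\sigma-|\tau|^2=\frac{1-|\xi|^2}{|1-\xi_1|^2}.
\]
Automorphisms of the ball change $\log(1-|\xi|^2)$ by pluriharmonic functions. Hence there is a covering $F:\B^k\to\Omega_k$, with any prescribed value $F(0)$, such that $\varphi_k\circ F+\log(1-|\xi|^2)$ is pluriharmonic. This gives plurisubharmonicity and (T1).

Among the nonzero points of the discrete fiber $F^{-1}(F(0))$, choose one nearest to $0$. Call its distance $d$, and put $p=\tanh(d/2)$. This point has norm $\tanh d=b$, which is (T3). By the triangle inequality, $B_p$ is disjoint from its images under all nontrivial deck transformations. This is (T2).
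\end{proof}

To approach the ball, we fill in the hole of the annulus and rescale. Put $\varphi_{\B}(z)=-\log(1-|z|^2)$ on $\D$, so that $\Omega(\varphi_{\B})$ is the unit ball.

\begin{proposition}\label{prop:repair}
For all small $\eps>0$ there is a smooth function $\varphi^\eps$ on $\D$, with positive Laplacian, which has a touching model at $0$. The difference $\varphi^\eps-\varphi_{\B}$ is supported in a disc of radius $O(\eps)$ about $0$. It is bounded in $C^2$ and tends to zero in $C^1$.
\end{proposition}

\begin{proof}
Let $F:\D\to\Omega_1$ and $p$ come from Lemma~\ref{lem:spherical}, with $F(0)=1$. Choose $s_0<\pi/2$ such that $\bigl|\log|F|\bigr|\le s_0$ on $B_p$. Take a smooth positive function $\mu$ on $\mathbb R$ satisfying
\begin{gather*}
 \mu(s)=\sec^2s\quad(|s|\le s_0),\qquad
 \mu(s)\le\sec^2s\quad(|s|<\pi/2),\\
 \mu(s)=4e^{2s}\quad(|s|\text{ large}),\qquad
 \int_{\mathbb R}\bigl(\mu(s)-4e^{2s}\bigr)\,ds=0.
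\end{gather*}
The last condition can be arranged by changing $\mu$ on a compact subset of $(\pi/2,\infty)$, since $4e^{2s}$ has infinite integral on this half-line.

Let $\theta$ solve $\theta''=\mu-4e^{2s}$ and vanish for large $s$. By the integral condition, $\theta$ is constant near $-\infty$. Thus $\vartheta(z)=\theta(\log|z|)$ is smooth and compactly supported on $\C$, and $\psi=|z|^2+\vartheta$ has positive Laplacian. The function $e^{2s}+\theta(s)+\log\cos s$ has second derivative $\mu-\sec^2s$. It is therefore concave on $(-\pi/2,\pi/2)$ and affine on $[-s_0,s_0]$. So there are constants $c_1,c_2$ with
\begin{equation}\label{eq:filled}
 \psi\le\varphi_1+c_1\log|z|+c_2\quad\text{on }\Omega_1,
 \qquad\text{with equality on }F(B_p).
\end{equation}

Choose $R$ so that the disc $|z-1|\le R$ contains $\Omega_1$ and the support of $\vartheta$. Let $\chi$ be a smooth cutoff, equal to one on $|z|\le R$ and supported in $|z|<2R$. Define
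\[
 \varphi^\eps(z)=\varphi_{\B}(z)+\eps^2\vartheta(1+z/\eps)
   -\chi(z/\eps)\bigl(\varphi_{\B}(z)-|z|^2\bigr).
\]
Since $\varphi_{\B}-|z|^2$ vanishes to fourth order at $0$, the last term is $O(\eps^2)$ in $C^2$. The middle term is $O(1)$ in $C^2$ and $O(\eps)$ in $C^1$. On $|z|\le R\eps$,
\begin{equation}\label{eq:core}
 \varphi^\eps(z)=\eps^2\bigl[\psi(1+z/\eps)-2\Re(z/\eps)-1\bigr],
\end{equation}
which has positive Laplacian. Outside this disc, $\Delta\varphi^\eps=\Delta\varphi_{\B}+O(\eps^2)>0$.

The map $F^\eps=\eps(F-1)$ satisfies (T2) and (T3), and it takes values in $|z|\le R\eps$. By \eqref{eq:filled} and \eqref{eq:core}, there is a harmonic function $H$ on $\D$ such that
\[
 \varphi^\eps\circ F^\eps\le-\eps^2\log(1-|\xi|^2)+H,
\]
with equality on $B_p$. Writing $H=2\Re h$ gives (T1) with $\lambda=\eps^2$.
\end{proof}

\section{Exact preservation in the interior}\label{sec:preservation}

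The boundary circle of the disc $\ell_q$ lies over $|\xi|=q$. For $q\le p$ it therefore lies where the correction $\beta$ vanishes. These discs fill the cone
\[
 \mathcal C_p=\{(\xi,\eta)\in E:|\xi|\le pM(\xi,\eta)\}.
\]

\begin{theorem}[Preservation on the cone]\label{thm:preservation}
Suppose that $\varphi$ has a touching model at $z_0$. Put $\Omega=\Omega(\varphi)$, $a=(z_0,0)$ and $\Phi(\xi,\eta)=(F(\xi),e^{-h(\xi)}\eta)$. Then $\Phi(E)\subset\Omega$, and
\[
 G_\Omega(\Phi(\cdot),a)=\log M\qquad\text{on }\mathcal C_p.
\]
For $\mathbf e$ as in {\rm(T3)} and every $\mathbf e'$, all the points $\Phi(\ell_p(\zeta))$ with $0<|\zeta|<1$ are singular.
\end{theorem}

\begin{proof}
At $(z,w)=\Phi(\xi,\eta)$ we have
\begin{equation}\label{eq:pullback}
 \log|w|^2+\varphi(z)=\log|\eta|^2-\lambda\log(1-|\xi|^2)-\beta(\xi).
\end{equation}
Since $\beta\ge0$, this shows $\Phi(E)\subset\Omega$. The function $u=G_\Omega(\Phi(\cdot),a)$ is negative and plurisubharmonic. By (T3) it has poles at both $(0,0)$ and $(b\mathbf e,0)$. In particular, $u\le\log M$ by \eqref{eq:schwarz}.

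For the opposite inequality, fix $0<q<p$ and put $t=\lambda q^2/(1-q^2)$. Define
\begin{equation}\label{eq:chi}
 \chi_q(\xi)=t\log\frac{|\xi|^2}{q^2}+\lambda\log\frac{1-|\xi|^2}{1-q^2}
 \quad(|\xi|\le q),\qquad\chi_q(\xi)=0\quad(|\xi|\ge q).
\end{equation}
As a function of $s=\log|\xi|^2$, the weight $-\lambda\log(1-|\xi|^2)$ is convex and increasing. Adding $\chi_q$ replaces it, for $s\le\log q^2$, by its tangent line at $\log q^2$. Hence $\chi_q\le0$, and $-\lambda\log(1-|\xi|^2)+\chi_q$ is plurisubharmonic.

By (T2), $F$ maps $B_p$ biholomorphically onto an open subset of $\Sigma$. Transfer $\chi_q$ to this set and extend it by zero, obtaining a function $\widetilde\chi_q$ on $\Sigma$. Then $\varphi+\widetilde\chi_q$ is plurisubharmonic on $F(B_p)$ by (T1), and it equals $\varphi$ off the compact set $F(\overline{B_q})$. Therefore
\begin{equation}\label{eq:competitor}
 V_q(z,w)=\frac{\log|w|^2+\varphi(z)+\widetilde\chi_q(z)}{2(1+t)}
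\end{equation}
is negative and plurisubharmonic on $\Omega$. Near $a$,
\[
 V_q\le\frac{\log|w|+t\log|z-z_0|}{1+t}+O(1),
\]
so $V_q$ has a pole at $a$. It follows that $V_q\le G_\Omega(\cdot,a)$.

On $\ell_q$ we have $|\xi|=q|\zeta|$, $|\eta|^2=(1-q^2)^\lambda|\zeta|^2$ and $\beta=0$, for any choice of the two unit vectors. By \eqref{eq:pullback} and \eqref{eq:chi}, the numerator in \eqref{eq:competitor} equals $(1+t)\log|\zeta|^2$ there. Thus $u(\ell_q(\zeta))\ge\log|\zeta|$ for $0<q<p$. Upper semicontinuity extends this to $q=0$ and $q=p$, and so $u=\log M$ on $\mathcal C_p$.

The map $\Phi$ is biholomorphic on $E\cap\{|\xi|<p\}$, and this open set contains $\mathcal C_p$. The last assertion now follows from Proposition~\ref{prop:drop}.
\end{proof}

When $k=1$, letting $\mathbf e'$ vary shows that the singular set contains
\begin{equation}\label{eq:hypersurface}
 \Phi\bigl(\{(\xi,\eta)\in E\setminus\{0\}:|\xi|=pM(\xi,\eta)\}\bigr).
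\end{equation}
This is a real analytic hypersurface, and its closure contains $a$. By \eqref{eq:pullback}, its closure also meets $\partial\Omega$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $k=1$, $l=n-1$ and $\Omega^\eps=\Omega(\varphi^\eps)$, with $\varphi^\eps$ from Proposition~\ref{prop:repair}. The defining function $|w|^2-e^{-\varphi^\eps(z)}$ agrees with that of the ball outside $|z|\le2R\eps$. The difference is bounded in $C^2$ and tends to zero in $C^1$, so it tends to zero in $C^{1,\alpha}$ by interpolation. For small $\eps$, the domain is therefore smoothly bounded and star-shaped about $0$.

On the modified part of the boundary we have $w\ne0$, and $\log|w|^2+\varphi^\eps$ is a defining function there. Its complex Hessian is semipositive, with kernel spanned by $(0,w)$. This vector is not complex tangential, so $\Omega^\eps$ is strongly pseudoconvex. Theorem~\ref{thm:preservation} supplies the hypersurface \eqref{eq:hypersurface}.
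\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}, cases {\rm(a)} and {\rm(b)}]
For (a), apply Lemma~\ref{lem:spherical} and Theorem~\ref{thm:preservation} with $k=1$ and $l=n-1$. For (b), a unitary change of $w$ preserves $\Omega_n$ and moves the pole into $\Omega_2\times\{0\}$. The same two results then apply with $k=2$ and $l=n-2\ge1$.
\end{proof}

\section{Extension to an open set of poles in dimension two}\label{sec:poles}

A general pole in $\Omega_2$ does not lie on the zero section of a Hartogs presentation. We handle such poles by assembling the Green function from two-pole Green functions of the ball. In this section $k=l=\lambda=1$, so that $E=\B^2$, and closures are taken in $\B^2$.

For distinct $a',a''\in\B^2$, let $G_{a'}$ be the Green function of the ball with pole $a'$. Let $G_{a',a''}$ be the largest negative plurisubharmonic function with poles at both points. An automorphism moves the pair to $(0,0)$ and $(b,0)$, where $p=\tanh(d(a',a'')/2)$. In these coordinates, put
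\[
 K(a',a'')=\B^2\setminus\mathcal C_p .
\]
This open cone is the union of the punctured complex geodesics through $a'$ whose Hermitian angle with the geodesic through $a''$ is less than $\arccos p$. The next lemma is contained in Coman's computation \cite{coman}; we include the short proof.

\begin{lemma}\label{lem:two-poles}
We have $G_{a',a''}=G_{a'}$ outside $K(a',a'')$. Moreover, $K(a',a'')\cup K(a'',a')=\B^2$.
\end{lemma}

\begin{proof}
The hyperbolic discs of radius $d(a',a'')/2$ about $0$ and $b$ are disjoint. The complements of the two cones project into these two discs, which proves the second assertion.

For the first, form \eqref{eq:competitor} with $\varphi=\varphi_{\B}$. Replace $\widetilde\chi_q$ by the sum of $\chi_q$ and its transfer to $b$ under an automorphism of $\D$. The two supports are disjoint for $q<p$. The resulting function is negative and plurisubharmonic, has both poles, and equals $\log|\zeta|$ on $\ell_q$. Upper semicontinuity and \eqref{eq:schwarz} finish the proof as before.
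\end{proof}

Identify $S_2$ with $\B^2$, and let $\Phi:\B^2\to\Omega_2$ be the covering \eqref{eq:covering}. The preimages of a pole $a$ are the points $a_j=\gamma^ja_0$, $j\in\mathbb Z$. Write $G_j=G_{a_j}$, $G_{j,j+1}=G_{a_j,a_{j+1}}$ and $K_j^\pm=K(a_j,a_{j\pm1})$.

\begin{proposition}\label{prop:chain}
Suppose that
\begin{equation}\label{eq:separated}
 \overline{K_0^+}\cap\overline{K_0^-}=\{a_0\}.
\end{equation}
Then the sets $K_j^+\setminus K_{j+1}^+$ partition $\B^2$, and $G_{\Omega_2}(\Phi(\cdot),a)=G_{j,j+1}$ on the $j$th of them. Every point of $\Phi(\partial K_0^+\setminus\{a_0\})$ is singular.
\end{proposition}

\begin{proof}
By $\gamma$-invariance, \eqref{eq:separated} holds at every $a_j$. Together with Lemma~\ref{lem:two-poles}, this gives
\begin{equation}\label{eq:nested}
 \overline{K_j^+}\subset\B^2\setminus K_j^-\subset K_{j-1}^+ .
\end{equation}
Suppose that a point belonged to every $K_j^+$. It would then lie in no $K_j^-$, so $G_j=G_{j-1,j}\le G_{j-1}$ at that point for all $j$. This is impossible, since $G_j<0$ and $G_j\to0$ pointwise as $|j|\to\infty$. Likewise, a point in no $K_j^+$ would satisfy $G_j\le G_{j+1}$ for all $j$, which is impossible. This proves the partition statement.

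Define $U=G_{j,j+1}$ on $K_j^+\setminus K_{j+1}^+$. This function is negative and $\gamma$-invariant. It is plurisubharmonic near every point that lies on no $\partial K_j^+$.

Consider a point of $\partial K_j^+\setminus\{a_j\}$. By \eqref{eq:separated} and \eqref{eq:nested}, it has a neighborhood contained in $K_{j-1}^+$ and disjoint from both $K_{j+1}^+$ and $K_j^-$. On the part of this neighborhood outside $K_j^+$, Lemma~\ref{lem:two-poles} gives $U=G_{j-1,j}=G_j=G_{j,j+1}$. Hence $U=G_{j,j+1}$ on the whole neighborhood. Near $a_j$, the function $U$ takes one of the values $G_{j-1,j}$ and $G_{j,j+1}$, and both are at most $G_j$. So $U$ is plurisubharmonic on $\B^2$, with a pole at each $a_j$.

It follows that $U$ descends to a competitor for $G_{\Omega_2}(\cdot,a)$. Thus $u=G_{\Omega_2}(\Phi(\cdot),a)$ satisfies $u\ge U$. Conversely, $u$ has a pole at every $a_j$, so $u\le G_{j,j+1}$ for all $j$. Hence $u=U$.

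In particular, $u=G_0$ outside $K_0^+\cup K_0^-$. Move $(a_0,a_1)$ to $((0,0),(b,0))$. By \eqref{eq:separated}, the complement of $K_0^+\cup K_0^-$ then contains a shell as in \eqref{eq:shell}. Proposition~\ref{prop:drop} applies, and $\Phi$ is locally biholomorphic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}, case {\rm(c)}]
Let $\nu_\pm$ be the unit tangent vectors at $a_0$ pointing toward $a_{\pm1}$, and put $H_j=\cosh d(a_0,a_j)$. Both cones $K_0^\pm$ have opening $\arccos p$, where $p^2=(H_1-1)/(H_1+1)$. The Hermitian angle satisfies the triangle inequality, so \eqref{eq:separated} holds whenever
\begin{equation}\label{eq:angle}
 |\langle\nu_+,\nu_-\rangle|<2p^2-1=\frac{H_1-3}{H_1+1}.
\end{equation}
This is an open condition on $a$, and it is invariant under rotations of $z$ and $w$. It remains to check it for $a=(1,\sqrt y)$ with $2/(1+C)<y<1$, where $C=\cosh\pi$.

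In $S_2$ we have $a_j=(e^{2\pi j},e^{\pi j}\sqrt y)$, and the distance is given by
\[
 \cosh d\bigl((\sigma,\tau),(\sigma',\tau')\bigr)
 =\frac{\bigl|(\sigma+\overline{\sigma'})/2-\tau\overline{\tau'}\bigr|}
 {\sqrt{(\Re\sigma-|\tau|^2)(\Re\sigma'-|\tau'|^2)}}.
\]
Hence $H_j=(\cosh\pi j-y)/(1-y)$, and $H_2-1=2(C+1)(H_1-1)$. Complex conjugation fixes all the $a_j$, so $\langle\nu_+,\nu_-\rangle$ is real. The law of cosines then reads $H_2=H_1^2-(H_1^2-1)\langle\nu_+,\nu_-\rangle$, which gives
\[
 \langle\nu_+,\nu_-\rangle=\frac{H_1-1-2C}{H_1+1}.
\]
As $C>1$, condition \eqref{eq:angle} is equivalent to $H_1>C+2$, that is, to $y>2/(1+C)$.
\end{proof}

\section{Consequences for the Azukawa metric}\label{sec:consequences}

The Azukawa metric of $\Omega$ at $a$ is
\[
 A_\Omega(a;X)=\limsup_{\zeta\to0}|\zeta|^{-1}\exp G_\Omega(a+\zeta X,a).
\]

\begin{corollary}\label{cor:azukawa}
For every domain and pole in Theorems~\ref{thm:main} and~\ref{thm:analytic}, the function $A_\Omega(a;\cdot)$ has no second-order Taylor expansion at some nonzero vector.
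\end{corollary}

\begin{proof}
The function $(\zeta,X)\mapsto G_\Omega(a+\zeta X,a)-\log|\zeta|$ is plurisubharmonic for $\zeta\ne0$ and locally bounded above. It therefore extends plurisubharmonically across $\zeta=0$. A subharmonic function of one variable equals its punctured upper limit at each point. So the value of the extension at $(0,X)$ is $\log A_\Omega(a;X)$, and this value may be computed along any holomorphic graph $X(\zeta)$ with $X(0)=X$.

Take the graph defined by $a+\zeta X(\zeta)=\Phi(\ell_q(\zeta))$. With $X_q=d\Phi_0(\ell_q'(0))\neq0$, and with $v$ as in \eqref{eq:defect}, we obtain
\[
 \log A_\Omega(a;X_q)=-v(0,q).
\]
The right side vanishes for $q\le p$ close to $p$. By \eqref{eq:drop}, it is at most $-c(q-p)^2$ for $q>p$ close to $p$, with $c>0$. Hence there is no second-order expansion at $X_p$.
\end{proof}

\section{Discussion}\label{sec:discussion}

At $J=2$, the curve $C_J$ splits into two discs that meet at the boundary point $m=1$. For $J>2$ they are joined, and a branch point enters the interior. This change takes place near the boundary of the domain. Superharmonicity of the defect \eqref{eq:defect} carries its effect along the whole disc, down to the pole.

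The domains of Theorem~\ref{thm:main} are contractible, so the loss of regularity is not caused by the topology of the domain. The role of the second pole in the ball is played by a second preimage of the single pole under the model map. Condition (T3) places that preimage at exactly twice the hyperbolic radius of the ball on which the model is preserved.

Three refinements are not proved here. We do not treat every pole of $\Omega_2$, since \eqref{eq:separated} fails near $w=0$. The star-shaped examples are smooth but not real analytic. Finally, we do not show that the singular set persists under arbitrary small smooth perturbations of the boundary. None of these is needed for the negative answer to \eqref{eq:question}.

\section*{Use of generative AI}
An AI system produced the arguments and the text of this paper. They have not been independently refereed.

\begin{thebibliography}{99}

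\bibitem{bedford-demailly}
E.~Bedford and J.-P.~Demailly, \emph{Two counterexamples concerning the pluri-complex Green function in $\C^n$}, Indiana Univ. Math. J. \textbf{37} (1988), 865--867.

\bibitem{blocki}
Z.~B\l ocki, \emph{The $C^{1,1}$ regularity of the pluricomplex Green function}, Michigan Math. J. \textbf{47} (2000), 211--215.

\bibitem{burns-shnider}
D.~Burns and S.~Shnider, \emph{Spherical hypersurfaces in complex manifolds}, Invent. Math. \textbf{33} (1976), 223--246.

\bibitem{coman}
D.~Coman, \emph{The pluricomplex Green function with two poles of the unit ball of $\C^n$}, Pacific J. Math. \textbf{194} (2000), 257--283.

\bibitem{dgz}
S.~Dinew, V.~Guedj and A.~Zeriahi, \emph{Open problems in pluripotential theory}, Complex Var. Elliptic Equ. \textbf{61} (2016), 902--930; arXiv:1511.00705.

\bibitem{edigarian-zwonek}
A.~Edigarian and W.~Zwonek, \emph{Invariance of the pluricomplex Green function under proper mappings with applications}, Complex Variables Theory Appl. \textbf{35} (1998), 367--380.

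\bibitem{guan}
B.~Guan, \emph{The Dirichlet problem for complex Monge--Amp\`ere equations and regularity of the pluri-complex Green function}, Comm. Anal. Geom. \textbf{6} (1998), 687--703; correction, \textbf{8} (2000), 213--218.

\bibitem{guo-sheng}
Guo Wenjiong and Sheng Zekun, \emph{Branched covers and fiberwise degeneration along weak K\"ahler geodesics}, arXiv preprint, November 2026.

\bibitem{lempert}
L.~Lempert, \emph{La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule}, Bull. Soc. Math. France \textbf{109} (1981), 427--474.

\bibitem{ross-discs}
J.~Ross and D.~Witt Nystr\"om, \emph{Harmonic discs of solutions to the complex homogeneous Monge--Amp\`ere equation}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{122} (2015), 315--335.

\bibitem{ross-duality}
J.~Ross and D.~Witt Nystr\"om, \emph{Applications of the duality between the complex Monge--Amp\`ere equation and the Hele-Shaw flow}, arXiv:1509.02665.

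\bibitem{ross-maximal}
J.~Ross and D.~Witt Nystr\"om, \emph{On the maximal rank problem for the complex homogeneous Monge--Amp\`ere equation}, Anal. PDE \textbf{12} (2019), 493--503.

\end{thebibliography}
\end{document}
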